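\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
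\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title{\bfseries Exact boundary controllability and rapid stabilization of multi-dimensional first-order quasilinear hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove local exact boundary controllability in $H^s$, $s>d/2+1$, for symmetrizable quasilinear hyperbolic systems in several space dimensions. Under a unique continuation condition, the result holds in every time exceeding the longest time that a ray spends in the domain. Under the same hypotheses, a dynamic feedback using only boundary measurements gives any prescribed exponential decay rate. No dissipation is assumed. The steady state may be non-constant, the multiplicities may vary, and the boundary may be characteristic and have corners. For constant multiplicities the time is optimal, up to rays touching the boundary. We verify the hypotheses for constant states without stationary waves and for all non-trapping subsonic steady flows of the compressible Euler equations. We also show that the Euler equations are exactly controllable between neighborhoods of any two constant states.
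\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the boundary control of the multi-dimensional (multi-D) quasilinear hyperbolic system
\begin{equation}\label{eq:system}
\begin{cases}
U_t+\displaystyle\sum_{j=1}^dA_j(x,U)U_{x_j}=Q(x,U),&t>0,\ x\in\Om,\\
\Pi_-(x,h)(U-h)=0,&t>0,\ x\in\Ga,\\
U(0,x)=U_0(x),&x\in\Om.
\end{cases}
\end{equation}
Here $\Om\subset\R^d$, $d\ge2$, is a bounded Lipschitz domain with boundary $\Ga$ and outward unit normal $\nu$. The maps $A_j$ and $Q$ are smooth for $x$ near $\overline\Om$ and $U$ near $0\in\R^n$, and $Q(x,0)=0$. Since they may depend on $x$, any smooth steady state can be moved to $U=0$. We write $A_\nu=\sum_j\nu_jA_j$ and denote by $\Pi_-(x,h)$ the spectral projector of $A_\nu(x,h)$ for its negative eigenvalues. The control $h=h(t,x)\in\R^n$ therefore prescribes only the incoming components of $U$.

We address two questions. Can every small state be steered exactly to every other small state, and in what time? Can a boundary feedback stabilize $U=0$ when the system has no damping, or when its source term is destabilizing?

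In one dimension (1-D), both questions have classical answers if no characteristic speed vanishes. Following Russell \cite{Russell} and Cirin\`a \cite{Cirina}, Li and Rao \cite{LiRao,Li} proved local exact controllability. With controls at both ends, any time exceeding the crossing time of the slowest wave suffices. Backstepping gives stabilization at an arbitrary rate \cite{CVKB,HVDK}, and a vanishing speed can sometimes be removed by the return method \cite{CGW}.

Much less is known for multi-D first-order systems. Linear systems have been stabilized by Lyapunov methods in \cite{HT,YY,BaiHayat}. The starting point of our work is the recent paper of Yang \cite{Yang}. It proves nonlinear exponential $H^s$ stability of a constant state, assuming a non-characteristic boundary and strict Lyapunov inequalities in the interior and on the boundary. It also proposes to treat non-constant steady states and to relax the interior inequality by observability estimates. On controllability, the closest result we know is due to Li, L\"u, Wang and Yang \cite{LLWY}. They treat linear, possibly stochastic, symmetric systems for which
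\begin{equation}\label{eq:oneway}
\sum_j\eta_{x_j}(x)A_j(x)\le-c_0I
\end{equation}
for some function $\eta$ and some $c_0>0$. This requires all waves to cross the level sets of $\eta$ in the same direction. It covers uniform supersonic gas flow and excludes subsonic flow. Nonlinear multi-D results are available for other classes of equations, including scalar quasilinear wave equations \cite{Yao,ZhouLei}, the incompressible Euler equations \cite{Coron96,Glass}, and the compressible Navier--Stokes equations \cite{EGG}. For the compressible Euler equations, Nersisyan \cite{Nersisyan} proved approximate controllability by a distributed force.

We prove multi-D counterparts of the Li--Rao theorem (Theorem~\ref{thm:control}) and of rapid stabilization (Theorem~\ref{thm:feedback}), and apply them to the compressible Euler equations (Theorem~\ref{thm:euler}). To our knowledge, these are the first such results for general multi-D quasilinear systems, and for subsonic inviscid compressible flow with vorticity. On the smooth bounded domains of \cite{Yang}, our hypotheses follow from symmetrizability and the non-characteristic condition alone. Our feedback is dynamic, whereas that of \cite{Yang} is static and local.

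The 1-D proofs diagonalize the system or exchange the roles of $t$ and $x$. In multi-D the matrices $A_j$ do not commute, and the sideways Cauchy problem is generally ill-posed. A direct perturbation argument also fails, because $(A_j(x,U)-A_j(x,0))U_{x_j}$ loses a derivative. Our main tool is an energy estimate with the weight
\[
e^{-\beta t}\,\Phi\bigl(t-\theta(x,\omega)\bigr).
\]
Here $\omega$ is the direction of the space-time frequency, $\Phi$ is a smoothed step function, and $\theta$ increases at least at unit rate along rays. The dependence on $\omega$ lets different waves leave in different directions, which removes the restriction \eqref{eq:oneway}. Because the weight is scalar, no diagonalization is needed. For the same reason, the estimate survives symmetric Lipschitz perturbations of the principal part, even if they change the multiplicities. This prevents the loss of a derivative.

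Several ingredients have well-known origins. Constructing boundary controls on a larger domain goes back to Russell and Littman \cite{Russell,Littman}, and Fursikov \cite{Fursikov} used it for stabilization. Ray conditions and the compactness--uniqueness argument come from \cite{RT,BLR}. Positive commutators for symmetric systems with variable multiplicities were developed by Ivrii \cite{Ivrii}. Our escape function is modeled on those for vector fields and cone fields in \cite{DH,FS}. For the scalar wave equation, stability of observability under Lipschitz perturbations is proved in \cite{BDL}.

Section~\ref{sec:main} states the results. Sections~\ref{sec:control}, \ref{sec:feedback} and~\ref{sec:euler} prove the three theorems. Section~\ref{sec:failure} examines the necessity of the hypotheses. Appendix~\ref{app} contains the standard tools and the nonlinear estimate that we use.

\section{Assumptions and main results}\label{sec:main}

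\subsection{Assumptions and the boundary condition}

\begin{assumption}[Symmetrizability]\label{ass:sym}
There is a smooth symmetric positive definite matrix $M(x,U)$ such that every $M(x,U)A_j(x,U)$ is symmetric.
\end{assumption}

The substitution $U\mapsto M(x,0)^{1/2}U$ preserves the form of \eqref{eq:system}, so we assume throughout that $M(x,0)=I$. The matrices $A_j^0(x)=A_j(x,0)$ are then symmetric. With $Q_0(x)=Q_U(x,0)$, set
\[
\cA=-\sum_jA_j^0\pa_{x_j}+Q_0,\qquad A^0(x,\xi)=\sum_j\xi_jA_j^0(x),\qquad p(x,\tau,\xi)=\tau I+A^0(x,\xi).
\]
We denote by $\cA^*$ the formal adjoint of $\cA$.

\begin{definition}[Rays]\label{def:ray}
Let $\omega=(\tau,\xi)$ belong to the unit sphere $\Sp^d\subset\R^{1+d}$. To each unit vector $r\in\ker p(x,\omega)$ associate
\[
v=\bigl(r^\top A_1^0r,\dots,r^\top A_d^0r\bigr),\qquad
f=\bigl(0,-r^\top p_{x_1}r,\dots,-r^\top p_{x_d}r\bigr).
\]
Let $\mathcal H(x,\omega)$ be the convex hull of the vectors $(v,f-(f\cdot\omega)\omega)$. It is empty when $p(x,\omega)$ is invertible. A \emph{ray} is a Lipschitz curve $\gamma(t)=(x(t),\omega(t))$ with $\gamma'(t)\in\mathcal H(\gamma(t))$ for almost every $t$. The \emph{escape time} is
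\[
T_*=\sup\{\ell\ge0:\text{ some ray satisfies }x(t)\in\overline\Om\text{ for }0\le t\le\ell\}.
\]
\end{definition}

Suppose that the eigenvalues $\mu(x,\xi)$ of $A^0(x,\xi)$ have constant multiplicities for $\xi\ne0$. Then $r^\top(\pa A^0)r=\pa\mu$ for every unit eigenvector $r$ and every first derivative $\pa$. In this case the rays are the usual bicharacteristics $x'=\nabla_\xi\mu$, $\xi'=-\nabla_x\mu$, $\tau=-\mu$, with the frequency normalized.

\begin{assumption}[Non-trapping]\label{ass:nt}
$T_*<\infty$.
\end{assumption}

\begin{assumption}[Unique continuation]\label{ass:uc}
Neither $\cA^*$ nor $\cA$ has an eigenfunction in $C^\infty(\R^d;\mathbb C^n)$ supported in $\overline\Om$.
\end{assumption}

Section~\ref{sec:examples} shows that Assumption~\ref{ass:uc} follows from non-trapping for constant coefficients and for subsonic Euler flows.

Fix a real number $s>d/2+1$ and put
\[
\mathcal X^s([0,T])=C([0,T];H^s(\Om))\cap C^1([0,T];H^{s-1}(\Om)).
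\]
These functions are Lipschitz. By the next lemma, a control problem is solved once we have a suitable solution of the differential equation.

\begin{lemma}[The control determines the solution]\label{lem:unique}
Let $U$ be a Lipschitz solution of the differential equation in \eqref{eq:system} on $[0,T]\times\overline\Om$. Then $U$ is the only Lipschitz solution of \eqref{eq:system} with $U_0=U(0)$ and $h=U|_\Ga$.
\end{lemma}

\begin{proof}
The difference $W$ between another solution and $U$ satisfies $W_t+\sum_jA_j(x,U)W_{x_j}=O(|W|)$, and $\Pi_-(x,U)W=0$ on $\Ga$. The eigenspaces of $A_\nu(x,U)$ are orthogonal for $M(x,U)$. Hence $W^\top M(x,U)A_\nu(x,U)W\ge0$ on $\Ga$. Gronwall's inequality for $\int_\Om W^\top M(x,U)W\dd x$ gives $W=0$.
\end{proof}

If $\Ga$ is smooth and non-characteristic and $U$ is small, this boundary form is also positive on $\ker\Pi_-(x,0)$. One may then prescribe the usual incoming variable $\Pi_-(x,0)U$ instead.

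\subsection{Exact controllability}

\begin{theorem}\label{thm:control}
Let Assumptions~\ref{ass:sym}--\ref{ass:uc} hold, and let $T>T_*$ and $s>d/2+1$. There exist $\eps,C>0$ with the following property. Whenever $\norm{U_0}_{H^s(\Om)}+\norm{U_1}_{H^s(\Om)}\le\eps$, there is a control $h$ for which \eqref{eq:system} has a unique solution $U\in\mathcal X^s([0,T])$, and
\begin{equation}\label{eq:cost}
U(T)=U_1,\qquad
\sup_{0\le t\le T}\norm{U(t)}_{H^s(\Om)}\le C\bigl(\norm{U_0}_{H^s(\Om)}+\norm{U_1}_{H^s(\Om)}\bigr).
\end{equation}
\end{theorem}

The proof uses Assumption~\ref{ass:uc} only for $\cA^*$, and that condition is necessary. For constant multiplicities, the conclusion fails as soon as one ray remains in $\Om$ throughout $[0,T]$. Both facts are proved in Proposition~\ref{prop:failure}.

\subsection{Rapid stabilization}\label{sec:controller}

Embed a neighborhood of $\overline\Om$ in a large flat $d$-dimensional torus $\T$. Take a cutoff $0\le\psi_0(x)\le1$ supported in this neighborhood and equal to $1$ near $\overline\Om$. Replace $M$, $MA_j$ and $Q$ by $\psi_0M+(1-\psi_0)I$, $\psi_0MA_j$ and $\psi_0Q$. This extends the system to $\T$ and preserves Assumption~\ref{ass:sym} and the normalization. We use this extension in all the proofs.

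The state of the controller is a pair $(Y,\widehat U)$, where $Y$ is defined on $\Om'=\T\setminus\overline\Om$ and $\widehat U$ on $\T$. The feedback law is
\begin{equation}\label{eq:controller}
\begin{cases}
Y_t+\sum_jA_j(x,Y)Y_{x_j}=Q(x,Y)-\kappa\chi^2Y+\chi K_1\widehat U&\text{in }\Om',\\
\widehat U_t=(\cA-\kappa\chi^2+\chi K_1)\widehat U+K_2(\chi\widehat U-\chi Y)&\text{in }\T,\\
(I-\Pi_-(x,Y))(Y-U)=0,\qquad h=Y&\text{on }\Ga.
\end{cases}
\end{equation}
Here $\chi\in C^\infty(\T)$ vanishes near $\overline\Om$, $\kappa>0$, and $K_1,K_2$ are finite-rank operators with smooth kernels. The region $\Om'$ exists only within the controller. The only measured quantity is the non-incoming part of $U$ on $\Ga$.

We call the initial data \emph{compatible} if $U_0$ and $Y_0$ are restrictions of one function $\cU_0\in H^s(\T)$. Every $U_0\in H^s(\Om)$ admits such a $Y_0$, with $\norm{\cU_0}_{H^s(\T)}\le C\norm{U_0}_{H^s(\Om)}$. One may always take $\widehat U_0=0$.

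\begin{theorem}\label{thm:feedback}
Let Assumptions~\ref{ass:sym}--\ref{ass:uc} hold, and let $s>d/2+1$. For every $\lambda>0$ there exist $\chi,\kappa,K_1,K_2$ and $\eps,C>0$ with the following property. For compatible data with $\norm{\cU_0}_{H^s(\T)}+\norm{\widehat U_0}_{H^s(\T)}\le\eps$, the closed loop \eqref{eq:system}, \eqref{eq:controller} has a unique global Lipschitz solution. It is continuous in time with values in $H^s$, and for $t\ge0$,
\[
\norm{U(t)}_{H^s(\Om)}+\norm{Y(t)}_{H^s(\Om')}+\norm{\widehat U(t)}_{H^s(\T)}
\le Ce^{-\lambda t}\bigl(\norm{\cU_0}_{H^s(\T)}+\norm{\widehat U_0}_{H^s(\T)}\bigr).
\]
\end{theorem}

\subsection{Constant states and the Euler equations}\label{sec:examples}

For coefficients independent of $x$, the hypotheses reduce to an algebraic condition on the principal part. Let $\cV(\omega)$ be the convex hull of the group velocities $v$ in Definition~\ref{def:ray}.

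\begin{proposition}\label{prop:constant}
Let Assumption~\ref{ass:sym} hold with $A_j$, $Q$ and $M$ independent of $x$. Suppose that
\begin{equation}\label{eq:moving}
0\notin\cV(0,\xi)\qquad\text{for all }|\xi|=1.
\end{equation}
Then Assumptions~\ref{ass:nt} and~\ref{ass:uc} hold for every $\Om$ and every $Q$. Moreover $T_*\le\operatorname{diam}\Om/v_*$, where $v_*=\min\{|v|:v\in\cV(\omega),\ \omega\in\Sp^d\}>0$.
\end{proposition}

\begin{proof}
Every $v\in\cV(\tau,\xi)$ satisfies $\tau+v\cdot\xi=0$. Thus no $\cV(\omega)$ contains $0$, and $v_*>0$ by compactness. Along a ray $\omega$ is constant, so $(x(\ell)-x(0))/\ell\in\cV(\omega)$ by convexity. This bounds $T_*$.

Suppose that $\cA\varphi=z\varphi$ with $0\ne\varphi\in C_c^\infty$. The Fourier transform of $\varphi$ is nonzero on an open set, so the polynomial $\det(-iA^0(\xi)+Q_0-z)$ vanishes identically. Its terms of degree $n$ give $\det A^0(\xi)\equiv0$. Near a point $\xi\ne0$ where the rank of $A^0$ is maximal, choose a smooth unit vector $r(\xi)\in\ker A^0(\xi)$. Differentiating $A^0(\xi)r(\xi)=0$ gives $r^\top A_j^0r=0$ for all $j$, contrary to \eqref{eq:moving}. The argument for $\cA^*$ is the same.
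\end{proof}

For constant multiplicities, \eqref{eq:moving} says that no group velocity $\nabla_\xi\mu$ vanishes. A vanishing velocity gives a stationary ray. By Proposition~\ref{prop:failure}, \eqref{eq:moving} is then \emph{necessary and sufficient} for the conclusion of Theorem~\ref{thm:control} to hold in some time. If in addition $\Om$ is convex, $T_*$ is the optimal time. Indeed, contracting a segment in $\overline\Om$ towards an interior point produces rays in $\Om$ of every duration less than $T_*$.

\begin{example}[Non-characteristic boundaries]
For constant coefficients, a smooth bounded domain with non-characteristic boundary makes $A^0(\xi)$ invertible for all $\xi\ne0$ \cite[Proposition~3.1]{Yang}. Then $\cV(0,\xi)$ is empty, and both theorems apply with an arbitrary source term. For instance, the planar elasticity system of \cite[Example~2.1]{Yang} has wave speeds $c_p>c_s$. On a convex domain its optimal control time is $\operatorname{diam}\Om/c_s$, whether the damping coefficient is positive, zero or negative.
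\end{example}

We next consider a gas with pressure $q>0$, velocity $u\in\R^d$ and entropy $S\in\R$:
\begin{equation}\label{eq:euler}
\begin{cases}
q_t+u\cdot\nabla q+\rho c^2\dv u=F_1,\\
u_t+u\cdot\nabla u+\rho^{-1}\nabla q=F_2,\\
S_t+u\cdot\nabla S=F_3.
\end{cases}
\end{equation}
The density $\rho$ and the sound speed $c$ are smooth positive functions of $(q,S)$. The source $F$ is any smooth function of $(x,q,u,S)$, such as gravity, friction or a Coriolis force. A symmetrizer is $\operatorname{diag}((\rho c^2)^{-1},\rho I,1)$. The eigenvalues $u\cdot\xi$ and $u\cdot\xi\pm c|\xi|$ have constant multiplicities, and the rays are the streamlines and the sound rays. Deleting $S$ gives the isentropic Euler and Saint-Venant equations, to which the same proofs apply.

\begin{theorem}\label{thm:euler}
Let $s>d/2+1$.
\begin{enumerate}[(i)]
\item Let $(\bar q,\bar u,\bar S)$ be a smooth steady solution of \eqref{eq:euler} near $\overline\Om$, with $|\bar u|<\bar c$ on $\overline\Om$. Suppose that no streamline or sound ray remains in $\overline\Om$ for all $t\ge0$. Then Theorems~\ref{thm:control} and~\ref{thm:feedback} apply to this steady state.
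\item Let $F=0$, and let $\mathcal K\subset(0,\infty)\times\R^d\times\R$ be a compact set of constant states. There exist $\eps,T>0$ such that any two states within $H^s(\Om)$-distance $\eps$ of $\mathcal K$ are joined by a solution of \eqref{eq:euler} in $\mathcal X^s([0,T])$.
\end{enumerate}
\end{theorem}

For a uniform flow with $F=0$ in a ball of diameter $D$, the optimal time in Theorem~\ref{thm:control} is $D/\min\{|\bar u|,\,|\bar c-|\bar u||\}$. It is infinite at rest and at sonic speed. Part~(ii) includes these states, without the bound in \eqref{eq:cost}.

\section{Proof of Theorem~\ref{thm:control}}\label{sec:control}

Fix $T_*<T'<T$. Let $\Om_\delta=\{x:\operatorname{dist}(x,\Om)\le\delta\}$ and $\Lambda=(1-\Delta_x)^{1/2}$. We write $\norm{\cdot}_k$ for the norm of $H^k(\T)$ and $\norm{\cdot}_{k,T}$ for that of $L^2(0,T;H^k(\T))$.

\subsection{An escape function}

\begin{lemma}\label{lem:escape}
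Let $\cG\subset\R^N\times\R^N$ be compact, with convex fibers $\cG(y)=\{w:(y,w)\in\cG\}$. Suppose that no Lipschitz curve $\gamma$ on $[0,\ell]$ satisfies $(\gamma,\gamma')\in\cG$ almost everywhere. Then there is $\theta\in C^\infty(\R^N)$ with $0\le\theta\le\ell$ such that $w\cdot\nabla\theta(y)\ge1$ for all $(y,w)$ in a neighborhood of $\cG$.
\end{lemma}

\begin{proof}
Let $\cG_\eps$ be the open $\eps$-neighborhood of $\cG$. An \emph{$\eps$-path} is a continuous curve made of finitely many closed affine pieces, on each of which $(\gamma,\gamma')\in\cG_\eps$.

For some $\eps>0$, all $\eps$-paths have duration less than $\ell$. Otherwise there are $\eps_k$-paths $\gamma_k$ on $[0,\ell]$, with $\eps_k\to0$, which converge uniformly to a Lipschitz curve $\gamma$. Let $\gamma$ be differentiable at $t$, and let $\eta>0$. Since $\cG$ is compact, $\gamma_k'(t')$ lies in the closed $\eta$-neighborhood of $\cG(\gamma(t))$ for all large $k$ and all $t'$ close to $t$. This neighborhood is convex. It therefore contains the difference quotients of $\gamma_k$ near $t$, and hence $\gamma'(t)$. Letting $\eta\to0$ gives $\gamma'(t)\in\cG(\gamma(t))$, contrary to the hypothesis.

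Fix this $\eps$. Let $\theta_0(y)\in[0,\ell]$ be the supremum of the durations of the $\eps$-paths ending at $y$, or $0$ if there are none. Small translates of an $\eps$-path are $\eps$-paths, so $\theta_0$ is lower semicontinuous. Let $(y,w)\in\cG_{\eps/2}$, $|z|<\eps/4$, $t>0$ and $t|w|<\eps/4$. Appending a segment of velocity $w$ gives
\[
\theta_0(y-z+tw)\ge\theta_0(y-z)+t.
\]
The convolution of $\theta_0$ with a nonnegative mollifier supported in $\{|z|<\eps/4\}$ has the required properties.
\end{proof}

The graph of $\mathcal H$ over any compact set of points $x$ is compact, by Carath\'eodory's theorem. Apply Lemma~\ref{lem:escape} to the graph over $\overline\Om$, with $\ell=T'$. The neighborhood in the lemma contains the graph over $\Om_{\delta_0}$ for some small $\delta_0>0$. Cut off $\theta$ in $x$ away from $\Om_{\delta_0}$, restrict it to $\T\times\Sp^d$, and extend it to be homogeneous of degree zero in $\zeta=(\tau,\xi)$. With $\{p,\theta\}=\sum_j(A_j^0\theta_{x_j}-p_{x_j}\theta_{\xi_j})$, we obtain
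\begin{equation}\label{eq:escape}
0\le\theta\le T',\qquad
r^\top\{p,\theta\}r\ge|r|^2\quad\text{if }x\in\Om_{\delta_0},\ \omega\in\Sp^d,\ p(x,\omega)r=0.
\end{equation}

\subsection{The propagation estimate}

Consider the linear equation
\begin{equation}\label{eq:model}
\cL W:=W_t+\sum_j(A_j^0+a_j)W_{x_j}+\sigma W-BW=F\qquad\text{in }(0,T)\times\T.
\end{equation}
The matrices $a_j(t,x)$ are real and symmetric, with $\alpha:=\sum_j\norm{a_j}_{W^{1,\infty}}\le1$. The scalar function $\sigma\in C^\infty(\T)$ is nonnegative. Finally, $B=b(x,D_x)$ is a matrix pseudodifferential operator whose symbol lies in a fixed bounded subset of $S^0$. Constants may depend on this subset, but they depend on $\sigma$ only where indicated.

\begin{proposition}\label{prop:propagation}
Let $\chi\in C^\infty(\T;[0,1])$ equal $1$ outside $\Om_{\delta_0}$. For each $\eps>0$ there is $\alpha_\eps>0$ such that, if $\alpha\le\alpha_\eps$, every solution $W\in C([0,T];L^2)$ of \eqref{eq:model} satisfies
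\begin{equation}\label{eq:propagation}
\norm{W(T)}_0^2\le\eps\norm W_{0,T}^2+C_\eps\bigl(\norm{\chi W}_{0,T}^2+\norm F_{0,T}^2\bigr)+C_{\eps,\sigma}\norm W_{-1,T}^2.
\end{equation}
\end{proposition}

\begin{proof}
We use pseudodifferential operators on $\R\times\T$. Write $|\cdot|_k$ for the norm of $H^k(\R\times\T)$ and $(\cdot,\cdot)$ for the complex $L^2$ product. Extend $a_j$ to be constant in time for $t\le0$ and for $t\ge T$, and put $P=\pa_t+\sum_jA_j^0\pa_{x_j}$. We first estimate a function $Z\in C_c^\infty((0,T)\times\T)$. Note that $|Z|_{-1}\le\norm Z_{-1,T}$.

\smallskip\noindent(i) \emph{The weight.}
Let $\eta=(T-T')/4$. Choose a smooth nondecreasing $\Phi$ equal to $0$ on $(-\infty,\eta]$ and to $1$ on $[2\eta,\infty)$. Choose a smooth nonincreasing $m$ equal to $1$ on $(-\infty,T-2\eta]$ and to $0$ on $[T-\eta,\infty)$. Fix $\beta$ such that $\sum_j\pa_{x_j}A_j^0+b+b^*\le\beta I$ for all the symbols $b$ under consideration. Set
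\[
g=m(t)e^{-\beta t}\Phi(t-\theta(x,\zeta)),\qquad w(t)=-m'(t)e^{-\beta t}\ge0.
\]
The weight $g\ge0$ is supported in $\eta\le t\le T-\eta$. Since $\Phi(t-\theta)=1$ on the support of $m'$,
\[
e_0:=-(g_t+\beta g)I-\{p,g\}=wI+me^{-\beta t}\Phi'(t-\theta)\bigl(\{p,\theta\}-I\bigr).
\]
By \eqref{eq:escape}, $r^\top(e_0-wI)r\ge0$ whenever $p(x,\omega)r=0$ and $\chi(x)=0$. By compactness of the set of $(t,x,\omega,r)$ with $0\le t\le T$ and $|r|=1$, there is $N=N_\eps$ such that
\begin{equation}\label{eq:symbol}
e_0-wI+\eps I+N\bigl(p(x,\omega)^2+\chi^2I\bigr)\ge0\qquad\text{on }\R\times\T\times\Sp^d.
\end{equation}
Modify $g$ in $|\zeta|<1$ to make it smooth, and let $G=\frac12(\Op(g)+\Op(g)^*)$. This scalar self-adjoint operator does not depend on $\eps$ or $\sigma$.

\smallskip\noindent(ii) \emph{The operator $B$.}
The symbol $b(x,\xi)$ need not be a space-time symbol near the axis $\xi=0$, but $p$ is invertible there. Choose $C_1$ with $|A^0(x,\xi)|\le\frac12C_1|\xi|$. Let $\vartheta(\zeta)\in S^0$ take values in $[0,1]$ and, for $|\zeta|\ge1$, equal $1$ on $|\tau|\le C_1|\xi|$ and $0$ on $|\tau|\ge2C_1|\xi|$. Then $B'=B\vartheta(D)$ has the space-time symbol $b\vartheta\in S^0$. Composing $P$ with an operator whose symbol is $(1-\vartheta)(ip)^{-1}$ for $|\zeta|\ge1$ gives
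\begin{equation}\label{eq:elliptic}
|(B-B')Z|_0\le C|(1-\vartheta(D))Z|_0\le C\bigl(|PZ|_{-1}+|Z|_{-1}\bigr).
\end{equation}

\smallskip\noindent(iii) \emph{The commutator.}
We have $P^*=-P-\sum_j(\pa_{x_j}A_j^0)$. Since $G$ is scalar, the operator $G(P+\sigma-B')+(P+\sigma-B')^*G$ has order zero. Modulo $S^{-1}$, its symbol is
\[
e_0+g\Bigl((\beta+2\sigma)I-\sum_j\pa_{x_j}A_j^0-\vartheta(b+b^*)\Bigr)\ge e_0.
\]
The principal symbol of $P^*(1-\Delta_{t,x})^{-1}P$ is $p(x,\zeta/|\zeta|)^2$. Hence \eqref{eq:symbol} and G\aa rding's inequality \eqref{eq:garding} yield
\begin{equation}\label{eq:smooth}
\begin{aligned}
(wZ,Z)\le{}&2\re((P+\sigma-B')Z,GZ)+\eps|Z|_0^2\\
&+N\bigl(|PZ|_{-1}^2+|\chi Z|_0^2\bigr)+C_{\eps,\sigma}|Z|_0|Z|_{-1}.
\end{aligned}
\end{equation}

\smallskip\noindent(iv) \emph{The Lipschitz perturbation.}
By the symmetry of $a_j$,
\[
2\re(a_jZ_{x_j},GZ)=\bigl([G,a_j]Z_{x_j}+a_j[G,\pa_{x_j}]Z-(\pa_{x_j}a_j)GZ,\ Z\bigr).
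\]
The commutator estimate \eqref{eq:CM} bounds the absolute value of this by $C\alpha|Z|_0^2$. Writing $a_jZ_{x_j}=(a_jZ)_{x_j}-(\pa_{x_j}a_j)Z$, we also get
\[
|PZ|_{-1}\le|\cL Z|_{-1}+C\alpha|Z|_0+C_\sigma\norm Z_{-1,T}.
\]
Substitute $P+\sigma-B'=\cL-\sum_ja_j\pa_{x_j}+(B-B')$ in \eqref{eq:smooth}, and use these two bounds, \eqref{eq:elliptic} and Young's inequality. The terms containing $\alpha$ total at most $(C\alpha+C_\eps\alpha^2)|Z|_0^2$. For $\alpha\le\alpha_\eps$ we therefore have
\begin{equation}\label{eq:rough}
(wZ,Z)\le2\re(\cL Z,GZ)+4\eps|Z|_0^2+C_\eps\bigl(|\cL Z|_{-1}^2+|\chi Z|_0^2\bigr)+C_{\eps,\sigma}\norm Z_{-1,T}^2.
\end{equation}

\smallskip\noindent(v) \emph{Conclusion.}
By Friedrichs' mollifier lemma, \eqref{eq:rough} holds for every $Z\in L^2$ with compact support in $(0,T)\times\T$ and $\cL Z\in L^2$. Take $Z=\psi W$, where $\psi\in C_c^\infty((0,T);[0,1])$ equals $1$ near $[\eta,T-\eta]$. Then $\cL Z=\psi F+\psi'W$. Since $\psi'g=0$, the operator $\psi'G$ has order $-1$. Consequently,
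\[
|(\cL Z,GZ)|\le C\bigl(\norm F_{0,T}+\norm W_{-1,T}\bigr)\norm W_{0,T},\qquad
|\cL Z|_{-1}\le C\bigl(\norm F_{0,T}+\norm W_{-1,T}\bigr).
\]
Thus $\int_0^Tw(t)\norm{W(t)}_0^2\dd t$ is bounded by the right side of \eqref{eq:propagation}, with $5\eps$ in place of $\eps$. By \eqref{eq:energy}, $\norm{W(T)}_0^2\le C(\norm{W(t)}_0^2+\norm F_{0,T}^2)$ with $C$ independent of $\sigma$. Multiply by $w(t)$, integrate, and rename $\eps$.
\end{proof}

\subsection{Unique continuation, observability and the fixed point}

\begin{lemma}\label{lem:uc}
Let $\cA'$ be $\cA$ or $-\cA^*$. There is $\delta\in(0,\delta_0)$ such that, for every $k\in\R$, the only solution $\varphi\in C([0,T];H^k(\T;\mathbb C^n))$ of $\varphi_t=\cA'\varphi$ supported in $[0,T]\times\Om_\delta$ is zero.
\end{lemma}

\begin{proof}
Both choices of $\cA'$ have principal part $-\sum_jA_j^0\pa_{x_j}$. Let $\varphi$ be a solution supported in $[0,T]\times\Om_{\delta_0/2}$, and choose $\chi$ in Proposition~\ref{prop:propagation} to vanish near $\Om_{\delta_0/2}$. For $0<\varrho\le1$, put $J=(1+\varrho\Lambda)^{-1}\Lambda^{k+1}$ and $W=J\varphi\in C([0,T];L^2)$. Any pseudodifferential operator $E$ satisfies
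\[
(1+\varrho\Lambda)^{-1}E(1+\varrho\Lambda)=E+\frac{\varrho\Lambda}{1+\varrho\Lambda}\,\Lambda^{-1}[E,\Lambda].
\]
Hence $J\cA'J^{-1}-\cA'$ has order $0$ and $\chi-J\chi J^{-1}$ has order $-1$, uniformly in $\varrho$. So $W$ solves \eqref{eq:model} with $a_j=0$, $\sigma=0$, $F=0$, and $\chi W=(\chi-J\chi J^{-1})W$ is bounded in $L^2$ by $C\norm W_{-1,T}$. When $\sigma=0$ the energy estimate also holds backwards, so the first term on the right of \eqref{eq:propagation} can be absorbed. Letting $\varrho\to0$ gives
\begin{equation}\label{eq:gain}
\sup_{0\le t\le T}\norm{\varphi(t)}_{k+1}\le C\norm\varphi_{k,T}\le C\norm{\varphi(0)}_k.
\end{equation}
By iteration, $\varphi$ is smooth.

For $0\le\delta\le\delta_0/2$, let $\mathcal N_\delta$ be the space of initial values of smooth solutions supported in $[0,T]\times\Om_\delta$. It is finite-dimensional by \eqref{eq:gain} and Rellich's theorem. These spaces decrease to $\mathcal N_0$ as $\delta\downarrow0$, so $\mathcal N_\delta=\mathcal N_0$ for small $\delta$. Finally, $\cA'$ maps $\mathcal N_0$ into itself and has no eigenvector there, by Assumption~\ref{ass:uc}. Thus $\mathcal N_0=\{0\}$.
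\end{proof}

From now on we fix $\chi\in C^\infty(\T;[0,1])$ vanishing near $\overline\Om$ and equal to $1$ outside $\Om_\delta$. A solution of $\varphi_t=\cA'\varphi$ with $\chi\varphi=0$ on $[0,T]$ is then zero.

To freeze the coefficients, put $\widehat Q(x,V)=\int_0^1Q_U(x,zV)\dd z$, so that $Q(x,V)=\widehat Q(x,V)V$. Define
\begin{gather*}
L_VU=U_t+\sum_jA_j(x,V)U_{x_j}-\widehat Q(x,V)U,\\
\cB_r=\bigl\{V:\norm V_{L^\infty(0,T;H^s(\T))}+\norm{V_t}_{L^\infty(0,T;H^{s-1}(\T))}\le r\bigr\}.
\end{gather*}
For $V\in\cB_r$ with $r$ small, set $N_V=M(x,V)^{1/2}$ and $Z=N_V\Lambda^sU$. Proposition~\ref{prop:reduction} gives
\begin{equation}\label{eq:reduction}
N_V\Lambda^sL_VU=Z_t+\sum_j(A_j^0+a_j)Z_{x_j}-B_sZ-R(t)Z.
\end{equation}
Here $B_s=\Lambda^s\cA\Lambda^{-s}+\sum_jA_j^0\pa_{x_j}$ has order zero, the $a_j$ are symmetric, and
\begin{equation}\label{eq:small}
\alpha+\norm{N_V-I}_{W^{1,\infty}}+\operatorname*{ess\,sup}_t\norm{R(t)}_{L^2\to L^2}\le Cr.
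\end{equation}

\begin{proposition}\label{prop:linear}
There are $r_0,C_0>0$ with the following property. For $V\in\cB_{r_0}$ and $U_0,U_1\in H^s(\T)$, put $r=C_0(\norm{U_0}_s+\norm{U_1}_s)$. Then there exist $U\in\cB_r$ and $f$ such that
\[
L_VU=\chi f,\qquad U(0)=U_0,\qquad U(T)=U_1,\qquad\sup_t\norm{\chi f(t)}_s\le r.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:reduction}, this is a control problem for $Z$ in $L^2$, with control $\Lambda^sf$ and control operator $\mathcal C_V=N_V\Lambda^s\chi\Lambda^{-s}$. The adjoint equation is
\begin{equation}\label{eq:adjoint}
\varphi_t+\sum_j(A_j^0+a_j)\varphi_{x_j}+\Bigl(B_s^*+\sum_j\pa_{x_j}A_j^0\Bigr)\varphi=-\Bigl(R^*+\sum_j\pa_{x_j}a_j\Bigr)\varphi.
\end{equation}
We claim that, uniformly for $V\in\cB_{r_0}$ with $r_0$ small, its solutions satisfy
\begin{equation}\label{eq:obs}
\norm{\varphi(T)}_0\le C\norm{\mathcal C_V^*\varphi}_{0,T}.
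\end{equation}

Otherwise there are $V_k\in\cB_{1/k}$ and solutions $\varphi_k$ with $\norm{\varphi_k(T)}_0=1$ and $\norm{\mathcal C_{V_k}^*\varphi_k}_{0,T}\to0$. The $\varphi_k$ are bounded in $C([0,T];L^2)$, and their time derivatives are bounded in $L^\infty(0,T;H^{-1})$. A subsequence converges in $C([0,T];H^{-1})$ to some $\varphi$. By \eqref{eq:small},
\[
\varphi_t=-\Lambda^{-s}\cA^*\Lambda^s\varphi,\qquad\Lambda^{-s}\chi\Lambda^s\varphi=0.
\]
Lemma~\ref{lem:uc}, applied to $\Lambda^s\varphi$, gives $\varphi=0$. Hence $\norm{\varphi_k}_{-1,T}\to0$. Since $\Lambda^{-s}\chi\Lambda^s-\chi$ has order $-1$, also $\norm{\chi\varphi_k}_{0,T}\to0$. The right side of \eqref{eq:adjoint} tends to zero in $L^2$. Proposition~\ref{prop:propagation} now gives $1\le C\eps$ for every $\eps>0$, which is absurd. This proves \eqref{eq:obs}.

Given $\varphi(T)\in L^2$, solve \eqref{eq:adjoint}, and then solve the equation for $Z$ with $Z(0)=0$ and $\Lambda^sf=\mathcal C_V^*\varphi$. Duality gives $(Z(T),\varphi(T))_{L^2}=\norm{\mathcal C_V^*\varphi}_{0,T}^2$. By \eqref{eq:obs} and the Lax--Milgram theorem, the map $\varphi(T)\mapsto Z(T)$ has a uniformly bounded inverse on $L^2$. Adding the uncontrolled solution with the given initial value, we can reach any final value. The control satisfies
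\[
\sup_t\norm{f(t)}_s\le C\sup_t\norm{\varphi(t)}_0\le C(\norm{U_0}_s+\norm{U_1}_s).
\]
The energy estimate bounds $U$ in $H^s$, and the equation bounds $U_t$ in $H^{s-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Extend $U_0,U_1$ to $H^s(\T)$ with comparable norms. For small $\eps$ we have $r=C_0(\norm{U_0}_s+\norm{U_1}_s)\le r_0$. The set $\cB_r$ is convex, and it is compact in $C([0,T];L^2(\T))$ by the Arzel\`a--Ascoli theorem. For $V\in\cB_r$, let $\mathcal F(V)$ be the set of $U\in\cB_r$ such that
\[
U(0)=U_0,\quad U(T)=U_1,\quad L_VU=0\text{ in }(0,T)\times\Om,\quad\norm{L_VU}_{L^\infty(0,T;H^s(\T))}\le r.
\]
This set is convex, and it is nonempty by Proposition~\ref{prop:linear}.

Suppose that $V_k\to V$ and $U_k\to U$ in $\cB_r$, with $U_k\in\mathcal F(V_k)$. By interpolation, both sequences converge in $C([0,T];C^1(\T))$. Thus $L_{V_k}U_k\to L_VU$ in distributions, and $U\in\mathcal F(V)$ by weak-$*$ lower semicontinuity of the norm. So $\mathcal F$ has closed graph. The Kakutani--Fan--Glicksberg theorem \cite{Glicksberg} provides $U\in\mathcal F(U)$.

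Since $L_UU\in L^\infty(0,T;H^s)$, identity \eqref{eq:reduction} and Lemma~\ref{lem:energy} give $U\in C([0,T];H^s(\T))$. In $\Om$, the equation $L_UU=0$ is the differential equation in \eqref{eq:system}. Hence $U|_\Om\in\mathcal X^s([0,T])$, and \eqref{eq:cost} holds. Take $h=U|_\Ga$ and apply Lemma~\ref{lem:unique}.
\end{proof}

\section{Proof of Theorem~\ref{thm:feedback}}\label{sec:feedback}

We keep $T$ and $\chi$ from Section~\ref{sec:control}, and put $\cA_\kappa=\cA-\kappa\chi^2$ and $\eps_0=\frac12e^{-(\lambda+2)T}$. The damping takes care of high frequencies. The operators $K_1,K_2$ then move the finitely many remaining eigenvalues.

\begin{lemma}[High frequencies]\label{lem:high}
There are $\kappa,r_0,C>0$ such that, for $V\in\cB_{r_0}$, every solution $U\in C([0,T];H^s(\T))$ of $L_VU+\kappa\chi^2U=F$ satisfies
\begin{equation}\label{eq:high}
\norm{U(T)}_s\le\eps_0\norm{U(0)}_s+C\bigl(\norm U_{s-1,T}+\norm F_{s,T}\bigr).
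\end{equation}
For $V=0$, the same statement holds with $s-1$ in place of $s$.
\end{lemma}

\begin{proof}
By \eqref{eq:reduction}, $Z=N_V\Lambda^sU$ solves \eqref{eq:model} with $\sigma=\kappa\chi^2$, $B=B_s$ and right side $RZ+F'$, where
\[
F'=N_V\bigl(\Lambda^sF-\kappa[\Lambda^s,\chi^2]U\bigr).
\]
Since $N_V$ is Lipschitz, $\norm{F'}_{0,T}+\norm Z_{-1,T}\le C_\kappa(\norm U_{s-1,T}+\norm F_{s,T})$. The energy estimate \eqref{eq:energy} gives
\[
\norm Z_{0,T}^2+\kappa\norm{\chi Z}_{0,T}^2\le C\bigl(\norm{Z(0)}_0^2+\norm{F'}_{0,T}^2\bigr),
\]
with $C$ independent of $\kappa$. Inserting this in \eqref{eq:propagation}, we obtain
\[
\norm{Z(T)}_0^2\le C\bigl(\eps+C_\eps\kappa^{-1}+C_\eps r_0^2\bigr)\norm{Z(0)}_0^2+C_{\eps,\kappa}\bigl(\norm{F'}_{0,T}^2+\norm Z_{-1,T}^2\bigr).
\]
Choose first $\eps$ small, and then $\kappa$ large and $r_0$ small. For $V=0$, identity \eqref{eq:reduction} holds for every real $s$, with $N_V=I$, $a_j=0$ and $R=0$. So one large $\kappa$ serves for both statements.
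\end{proof}

\begin{lemma}[Low frequencies]\label{lem:low}
There are finite-rank operators $K_1,K_2$ with smooth real kernels such that the semigroups generated on $H^{s-1}(\T)$ by $\cA_\kappa+\chi K_1$ and $\cA_\kappa+K_2\chi$ have norms at most $Ce^{-(\lambda+1)t}$.
\end{lemma}

\begin{proof}
Let $X=H^{s-1}(\T)$. Lemma~\ref{lem:high} gives $\norm{e^{T\cA_\kappa}u}_{s-1}\le\eps_0\norm u_{s-1}+C\norm u_{s-2}$. After finitely many Fourier modes of $u$ are removed, the last term is less than $\eps_0\norm u_{s-1}/2$. Thus $e^{T\cA_\kappa}$ differs from a finite-rank operator by less than $e^{-(\lambda+2)T}$ in norm. The decomposition theorem for quasi-compact semigroups \cite[Section~V.3]{EN} yields an invariant splitting $X=X_u\oplus X_s$. The space $X_u$ is finite-dimensional and lies in the domain of $\cA_\kappa$, and the semigroup is $O(e^{-(\lambda+2)t})$ on $X_s$. The splitting is real, since $\cA_\kappa$ is. Let $\pi_u$ be the projection onto $X_u$.

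Suppose that a complex linear form $\ell$ on $X_u$ satisfies $\ell\cA_\kappa=z\ell$ and vanishes on $\pi_u(\chi C^\infty)$. Then $\varphi=\ell\pi_u\in H^{1-s}$ satisfies $\chi\varphi=0$ and $\cA^*\varphi=z\varphi$. Lemma~\ref{lem:uc}, applied to $e^{-zt}\varphi$, gives $\ell=0$. By the finite-dimensional Hautus test and pole placement, there is a linear map $K_1:X_u\to C^\infty(\T;\R^n)$ such that $\cA_\kappa+\pi_u\chi K_1$ has spectrum in $\{\re z<-\lambda-2\}$ on $X_u$. Extend $K_1$ by zero on $X_s$.

Lemma~\ref{lem:uc} for $\cA$ shows likewise that no eigenvector $u$ of $\cA_\kappa|_{X_u}$ satisfies $\chi u=0$. By the dual form of pole placement, there is $K_2:\chi X_u\to X_u$ such that $\cA_\kappa+K_2\chi$ has spectrum in the same half-plane on $X_u$. Extend $K_2$ to a bounded map from $X$ to $X_u$.

Both resulting generators are block triangular, so their semigroups are $O(e^{-(\lambda+3/2)t})$. Finally, approximate $K_1,K_2$ in operator norm on $X$ by finite-rank operators with smooth kernels. A sufficiently small bounded perturbation preserves decay at the rate $\lambda+1$.
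\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:feedback}]
The boundary conditions in \eqref{eq:system} and \eqref{eq:controller} together say that $U=Y$ on $\Ga$. Let $\cU$ equal $U$ in $\Om$ and $Y$ in $\Om'$. Lipschitz solutions of the closed loop then correspond exactly to Lipschitz solutions on $\T$ of
\begin{equation}\label{eq:closed}
L_{\cU}\,\cU+\kappa\chi^2\cU=\chi K_1\widehat U,\qquad
L_0\widehat U+\kappa\chi^2\widehat U=\chi K_1\widehat U+K_2\chi(\widehat U-\cU).
\end{equation}
This system is symmetrizable hyperbolic, and its nonlocal terms are bounded on every Sobolev space. Lipschitz solutions are unique by the $L^2$ estimate. By the standard local theory \cite{Kato,BGS}, a solution that is continuous in $H^s$ exists as long as its $H^s$ norm stays small.

Put $y=\norm\cU_s+\norm{\widehat U}_s$ and $l=\norm\cU_{s-1}+\norm{\widehat U}_{s-1}$. Suppose that $y\le r_1$ on $[0,t_1]$, and let $y^*=\sup_{0\le t\le t_1}e^{\lambda t}y(t)$. The constants below do not depend on $t_1$ or on the small number $r_1$.

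For the lower norm, set $E=\widehat U-\cU$ and $\mathcal R=L_0\cU-L_\cU\,\cU$. Then $\norm{\mathcal R}_{s-1}\le Cy^2$ by \eqref{eq:moser}, and
\[
\cU_t=(\cA_\kappa+\chi K_1)\cU+\chi K_1E+\mathcal R,\qquad E_t=(\cA_\kappa+K_2\chi)E-\mathcal R.
\]
Lemma~\ref{lem:low} and Duhamel's formula give
\begin{equation}\label{eq:lownorm}
l(t)\le Ce^{-(\lambda+\frac12)t}y(0)+C\int_0^te^{-(\lambda+\frac12)(t-t')}y(t')^2\dd t'\le Ce^{-\lambda t}\bigl(y(0)+r_1y^*\bigr).
\end{equation}

For the higher norm, the right sides of \eqref{eq:closed} are bounded in $H^s$ by $Cl$, because the kernels are smooth. Also $\norm{\cU_t}_{s-1}\le Cr_1$. For small $r_1$, Lemma~\ref{lem:high} therefore applies on every subinterval of length $T$, with $V=\cU$ and with $V=0$. It yields
\[
y(t)\le\eps_0\,y(t-T)+C\sup_{[t-T,t]}l\qquad(T\le t\le t_1).
\]
For $t\le\min\{T,t_1\}$, the energy estimate gives $y(t)\le Cy(0)$. Since $\eps_0e^{\lambda T}\le\frac12$, these bounds and \eqref{eq:lownorm} imply
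\[
y^*\le Cy(0)+\tfrac12y^*+Cr_1y^*.
\]
Fix $r_1$ with $Cr_1\le\frac14$. Then $y(t)\le C_*e^{-\lambda t}y(0)$ on $[0,t_1]$, for some $C_*\ge1$. If $y(0)\le r_1/(2C_*)$, the continuous function $y$ can never reach $r_1$. The solution is thus global and satisfies the stated estimate.
\end{proof}

\section{Proof of Theorem~\ref{thm:euler}}\label{sec:euler}

\subsection{Subsonic steady flows}

\begin{proof}[Proof of part (i)]
If arbitrarily long rays stayed in $\overline\Om$, a limit of their initial points would give a ray staying there for all $t\ge0$. Hence Assumption~\ref{ass:nt} holds.

Let $\varphi$ be a smooth eigenfunction of $\cA$ or $-\cA^*$ supported in $\overline\Om$. We undo the normalization $M(x,0)=I$ and write $\varphi=(q,u,S)$. With $X=\bar u\cdot\nabla$, in both cases
\begin{equation}\label{eq:eigen}
Xq+\bar\rho\bar c^2\dv u=O(\varphi),\qquad Xu+\bar\rho^{-1}\nabla q=O(\varphi),\qquad XS=O(\varphi).
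\end{equation}
Here $O(\cdot)$ denotes a linear expression with smooth coefficients. Apply $X$ to the first equation and use the divergence of the second. This gives
\begin{equation}\label{eq:pressure}
(X^2-\bar c^2\Delta)q=O(\varphi,\nabla\varphi).
\end{equation}
The operator on the left is elliptic because $|\bar u|<\bar c$.

Lemma~\ref{lem:escape}, applied to $\{(x,\bar u(x)):x\in\overline\Om\}$, provides $\theta_1(x)$ with $X\theta_1\ge1$ near $\overline\Om$. In particular $\theta_1$ has no critical point there. Put $\Psi=e^{N\theta_1}$ and
\[
[f]_k=\sum_{|\beta|\le k}\norm{e^{\gamma\Psi}\pa^\beta f}_{L^2}.
\]
We use H\"ormander's Carleman estimate for second-order elliptic operators with real principal part \cite[Section~8.3]{Hor63}; see also \cite{LRL}. For a fixed large $N$, all large $\gamma$, and all smooth $f$ supported in $\overline\Om$, it gives
\[
\gamma^{1/2}[f]_1+\gamma^{-1/2}[f]_2\le C[(X^2-\bar c^2\Delta)f]_0.
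\]
By \eqref{eq:pressure}, it follows that $[q]_1\le C\gamma^{-1/2}[\varphi]_1$ and $[q]_2\le C\gamma^{1/2}[\varphi]_1$.

The same weight suits the transport operator. Since $X\Psi>0$ on $\overline\Om$, the identity
\[
-\re\int e^{2\gamma\Psi}\bar f\,Xf\dd x=\int\bigl(\gamma X\Psi+\tfrac12\dv\bar u\bigr)e^{2\gamma\Psi}|f|^2\dd x
\]
gives $\gamma[f]_0\le C[Xf]_0$ for large $\gamma$. Apply this to $u$, $S$ and their first derivatives. By \eqref{eq:eigen},
\[
\gamma\bigl([u]_1+[S]_1\bigr)\le C\bigl([q]_2+[\varphi]_1\bigr)\le C\gamma^{1/2}[\varphi]_1.
\]
Altogether $[\varphi]_1\le C\gamma^{-1/2}[\varphi]_1$, so $\varphi=0$. This proves Assumption~\ref{ass:uc}.
\end{proof}

\subsection{Arbitrary constant states}

We use Coron's return method \cite{Coron96}, with plane waves as reference trajectories, in the spirit of the 1-D argument in \cite{CGW}.

\begin{proof}[Proof of part (ii)]
For constant states $a,b$, write $a\Rightarrow b$ if, in some fixed time, every state in an $H^s(\Om)$-neighborhood of $a$ can be steered to every state in a neighborhood of $b$. Solutions in $\mathcal X^s$ can be concatenated, so this relation is transitive. The set $\mathcal S=\{0<|u|<c\}$ is connected, since $d\ge2$. Theorem~\ref{thm:control} applies at each of its points by Proposition~\ref{prop:constant}. Hence $a\Rightarrow b$ for all $a,b\in\mathcal S$.

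A \emph{wave from $a$ to $b$} is a smooth solution on $[0,T_1]\times\R^d$, with bounded derivatives and values in a compact set of states, which equals $a$ on $\Om$ at time $0$ and $b$ on $\Om$ at time $T_1$. Extend a small $H^s(\Om)$ perturbation of $a$ to $H^s(\R^d)$ and add it to the initial value of the wave. By the local theory and the $H^s$ energy estimate \cite{Kato}, the perturbed solution exists up to time $T_1$ and stays close to the wave. So states near $a$ are steered to states near $b$. Solving backwards, we see that all states near $b$ are reached from states near $a$. To prove that $a\Rightarrow b$ for all $a,b$, it therefore suffices to link each constant state to $\mathcal S$ by a wave in each direction.

Suppose first that the velocity $u$ of the state is nonzero. Choose orthonormal vectors $e,e'$ whose span contains $u$, with $0<u_1:=u\cdot e<c$. Keep $q$ and $S$ constant. For every smooth $\phi$, the shear flow with velocity
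\[
u_1e+\phi(x\cdot e-u_1t)e'
\]
solves \eqref{eq:euler}. Take for $\phi$ a smooth step between $0$ and $u\cdot e'$, located upstream of $\Om$. Its two orientations give waves to and from the state with velocity $u_1e$, which lies in $\mathcal S$.

Suppose next that $u=0$. Fix a unit vector $e$, and let $\mathbf w(z)$ be the integral curve of the eigenvector field $(\rho c,e,0)$ starting from the given state. Its velocity component is $ze$, and the corresponding eigenvalue is $\mu(z)=z+c(\mathbf w(z))$. The function $\mathbf w(z(t,x\cdot e))$ solves \eqref{eq:euler} whenever $z_t+\mu(z)z_y=0$. Take $z(0,y)=z_0\phi(y)$, where $\phi$ is a fixed smooth step between $0$ and $1$ located upstream of $\Om$. As $z_0\to0$, the lifespan of the smooth solution tends to infinity, while its speeds exceed $\mu(0)/2>0$. For small $z_0>0$ the step thus crosses $\Om$ before it breaks. Its two orientations give waves to and from $\mathbf w(z_0)\in\mathcal S$.

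Finally, any transfer time can be increased by using $a\Rightarrow a$, waiting at $a$, and then using $a\Rightarrow b$. A finite covering of $\mathcal K\times\mathcal K$ now gives common values of $\eps$ and $T$.
\end{proof}

\section{Failure of controllability without the assumptions}\label{sec:failure}

\begin{proposition}\label{prop:failure}
Let Assumption~\ref{ass:sym} hold, and suppose that the conclusion of Theorem~\ref{thm:control} holds in time $T$ for the target $U_1=0$.
\begin{enumerate}[(i)]
\item The operator $\cA^*$ has no smooth eigenfunction supported in $\overline\Om$.
\item If the eigenvalues of $A^0(x,\xi)$ have constant multiplicities, no ray satisfies $x(t)\in\Om$ for all $t\in[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $u_0\in H^s(\Om)$, steer $\eps u_0$ to zero and divide the solution by $\eps$. By \eqref{eq:cost} and the equation, a subsequence converges in $C([0,T];L^2(\Om))$ as $\eps\to0$. The limit $u\in L^\infty(0,T;H^s(\Om))$ satisfies
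\[
u_t=\cA u\text{ in }(0,T)\times\Om,\qquad u(0)=u_0,\qquad u(T)=0.
\]
By linearity, such a $u$ also exists for complex $u_0$.

(i) Let $\cA^*\varphi=z\varphi$, with $\varphi$ smooth and supported in $\overline\Om$. Then $\varphi$ vanishes on $\Ga$, so $\int_\Om u(t)\cdot\varphi\dd x=e^{zt}\int_\Om u_0\cdot\varphi\dd x$. Taking $t=T$ and $u_0=\bar\varphi$ gives $\varphi=0$.

(ii) We use the classical argument by propagation of singularities. Let $(x(t),\xi(t))$ be a bicharacteristic of an eigenvalue $\mu$ that stays over $\Om$ for $0\le t\le T$. Let $\pi(x,\xi)$ be the eigenprojector of $\mu$. All operators below are properly supported in $\Om$. Since $\pi A^0=\mu\pi$, the operator $\Op(\pi)\cA+i\Op(\mu)\Op(\pi)$ has order zero. Call its principal symbol $c_0$. As $A^0-\mu I$ is invertible on the range of $I-\pi$, there is a symbol $k$ of degree $-1$ with $ik(A^0-\mu I)=c_0(I-\pi)$. Put
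\[
E=\Op(\pi+k),\qquad D=\pa_t+i\Op(\mu)-\Op(c_0).
\]
Then $E\cA+(i\Op(\mu)-\Op(c_0))E$ has order $-1$, and hence $DEu\in L^\infty(0,T;H^{s+1}_{\rm loc})$.

Let $b(t,x,\xi)$ be a scalar symbol of degree zero that is transported by the Hamiltonian flow of $\mu$. Choose it equal to $1$ on the bicharacteristic and supported in a thin conic neighborhood of it. Then $[D,\Op(b)]$ has order $-1$. The function $v=\Op(b)Eu$ is supported in a compact subset of $\Om$ and satisfies $Dv\in L^\infty(0,T;H^{s+1})$ and $v(T)=0$. Cut off the symbols of $D$ away from this subset. Since $\mu$ is real and scalar, the backward Cauchy problem for $D$ is well-posed in every Sobolev space \cite[Section~23.1]{Hor3}. Therefore $v(0)\in H^{s+1}$.

Thus the zero-order operator $\Op(b(0))E$ maps all of $H^s(\Om)$ into $H^{s+1}$, and it does so continuously by the closed graph theorem. This is impossible, because its principal symbol $b(0)\pi$ is nonzero at $(x(0),\xi(0))$.
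\end{proof}

\section{Conclusion}

Local exact boundary controllability and rapid stabilization extend from 1-D to multi-D symmetrizable quasilinear systems, for every $s>d/2+1$ and without any dissipation. The 1-D condition of nonzero speeds is replaced by non-trapping and unique continuation. For constant coefficients and for subsonic Euler flows, non-trapping alone suffices.

Some questions remain. Our controls act on the whole boundary, and uncontrolled walls would require reflected rays. The controller \eqref{eq:controller} is infinite-dimensional. For variable multiplicities, Assumption~\ref{ass:nt} is not always necessary: two uncoupled transport equations with opposite velocities violate it and are controllable. We do not know the sharp condition in that case.

\appendix
\section{Linear and nonlinear estimates}\label{app}

The first lemma is Friedrichs' theory for symmetric systems with Lipschitz coefficients; see \cite[Chapter~2]{BGS} and \cite{Kato}.

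\begin{lemma}[Energy estimate]\label{lem:energy}
Let $\cL$ be as in \eqref{eq:model}, let $R(t)$ be a strongly measurable family of operators of norm at most $1$ on $L^2(\T)$, and let $F\in L^2((0,T)\times\T)$. The equation $\cL W=RW+F$ has a unique solution in $C([0,T];L^2)$ with given $L^2$ data at any time $t_0$. Every solution in $L^2((0,T)\times\T)$ is of this form, and
\begin{equation}\label{eq:energy}
\sup_{t_0\le t\le T}\norm{W(t)}_0^2+\int_{t_0}^T\norm{\sigma^{1/2}W}_0^2\dd t\le C\bigl(\norm{W(t_0)}_0^2+\norm F_{0,T}^2\bigr),
\end{equation}
with $C$ independent of $\sigma$. If $\sigma=0$, the same bound holds for $0\le t\le t_0$.
\end{lemma}

We use the symbol classes $S^m=S^m_{1,0}$ and their usual calculus \cite[Section~18.1]{Hor3}. The estimates below pass from Euclidean space to $\R\times\T$ and $\T$ by localization. The first follows from the sharp G\aa rding inequality for systems \cite{LN}. The second is the Calder\'on--Coifman--Meyer commutator theorem \cite{CM}; see also \cite[Section~3.6]{Taylor}.

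\begin{lemma}[G\aa rding and commutator estimates]
Let $|\cdot|_k$ denote the norm of $H^k(\R\times\T)$. If a matrix symbol $e\in S^0$ satisfies $e+e^*\ge0$ for $|\zeta|\ge1$, then
\begin{equation}\label{eq:garding}
\re(\Op(e)Z,Z)\ge-C|Z|_0|Z|_{-1},
\end{equation}
with $C$ uniform on bounded sets of symbols. If $G$ is a scalar operator with symbol in $S^0$ and $a$ is bounded and Lipschitz, then
\begin{equation}\label{eq:CM}
|[G,a]Z_{x_j}|_0\le C\norm a_{W^{1,\infty}}|Z|_0.
\end{equation}
\end{lemma}

We also need the product, composition and Kato--Ponce estimates \cite{KP,Taylor}. Let $s>d/2+1$, let $F$ be smooth with $F(x,0)=0$, and let $\norm V_s$ be small. Then
\begin{equation}\label{eq:moser}
\begin{gathered}
\norm{av}_{s-1}\le C\norm a_{s-1}\norm v_{s-1},\qquad\norm{F(\cdot,V)}_s\le C\norm V_s,\\
\norm{[\Lambda^s,a]v}_0\le C\norm a_s\norm v_{s-1}.
\end{gathered}
\end{equation}

\begin{proposition}[Reduction to $L^2$]\label{prop:reduction}
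For $V\in\cB_r$ with $r$ small, \eqref{eq:reduction} and \eqref{eq:small} hold with symmetric matrices $a_j$.
\end{proposition}

\begin{proof}
Write $A_j=A_j(x,V)$, $N=N_V$ and $W=\Lambda^sU$. By the definition of $B_s$,
\[
\Lambda^sL_VU=W_t+\sum_jA_jW_{x_j}-B_sW-R_1W,
\]
where
\[
R_1=\Lambda^s\bigl(\widehat Q(x,V)-Q_0\bigr)\Lambda^{-s}-\sum_j[\Lambda^s,A_j-A_j^0]\pa_{x_j}\Lambda^{-s}.
\]
By \eqref{eq:moser}, $R_1$ has norm at most $Cr$ on $L^2$. Substituting $W=N^{-1}Z$ and multiplying by $N$ gives \eqref{eq:reduction}, with
\[
a_j=NA_jN^{-1}-A_j^0,\qquad
R=N(B_s+R_1)N^{-1}-B_s+N_tN^{-1}-\sum_jNA_j(N^{-1})_{x_j}.
\]
The matrix $NA_jN^{-1}=N^{-1}(MA_j)N^{-1}$ is symmetric. Sobolev embedding gives $\norm V_{W^{1,\infty}((0,T)\times\T)}\le Cr$. Since $M(x,0)=I$, all the bounds in \eqref{eq:small} follow.
\end{proof}

\end{document}
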